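# Finding forbidden minors with $O(\sqrt n\log^2 n)$ queries: a short proof

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kumar, Seshadhri and Stolman showed that an $H$-minor can be found in time $n^{1/2+o(1)}$ in any bounded-degree graph that is far from $H$-minor-free. We give a short proof based on the concavity of random-walk entropy, correlated sampling and the birthday paradox. The proof also improves the bound. For fixed $H$, degree bound and proximity parameter, $O(\sqrt n\log^2 n)$ queries suffice. This proves the $\tilde O(\sqrt n)$ conjecture of Benjamini, Schramm and Shapira.

## 1. Introduction

Let $G=(V,E)$ be a simple graph with $V=[n]$ and maximum degree at most $d$. A query $(v,i)$ returns the $i$th neighbor of $v$, or reports that there is none. An *$H$-minor* of $G$ is a family of disjoint, nonempty, connected vertex sets, one for each vertex of $H$, such that two sets are joined by an edge whenever the corresponding vertices of $H$ are adjacent. The graph $G$ is *$\varepsilon$-far* from $H$-minor-free if it still has an $H$-minor after any deletion of at most $\varepsilon dn$ edges. An algorithm that finds an $H$-minor in such graphs is a one-sided tester for $H$-minor-freeness.

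### Previous results

Benjamini, Schramm and Shapira [BSS, Conjecture 5.2] conjectured that for every $H$ there is a one-sided tester making $\tilde O(\sqrt n)$ queries. Czumaj et al. [CGRSSS] proved this for cycles and forests. They also showed that $\Omega(\sqrt n)$ queries are necessary whenever $H$ contains a cycle. Fichtenberger et al. [FLVW] obtained $\tilde O(n^{2/3})$ for $K_{2,k}$ and some related graphs. The best previous result for general $H$ is the following.

**Theorem 1** (Kumar, Seshadhri, Stolman [KSS1]). *Fix a graph $H$ on $r$ vertices and an arbitrarily small $\delta>0$. There is a randomized algorithm with running time*
$$d\,n^{1/2+O(\delta r^4)}+d\,\varepsilon^{-2\exp(2/\delta)/\delta}$$
*that outputs an $H$-minor with probability greater than $2/3$ whenever $G$ is $\varepsilon$-far from $H$-minor-free.*

To my knowledge, [KSS1] contains the only previous proof. The sequels [KSS2, KSS3] give two-sided testers and partition oracles, which do not imply Theorem 1.

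### What is new

We give a much shorter proof of a stronger statement.

**Theorem 2.** *Let $H$ be any graph on $r$ vertices, connected or not. There is a randomized algorithm that outputs either an $H$-minor of $G$ or nothing. If $G$ is $\varepsilon$-far from $H$-minor-free, it outputs an $H$-minor with probability at least $4/5$. It makes*
$$O\big(r^6\varepsilon^{-6}\sqrt n\,\log^2 n\big)+d\cdot\mathrm{poly}(r,1/\varepsilon,\log n)$$
*queries and runs in time*
$$O\big(r^6\varepsilon^{-6}\sqrt n\,\log^3 n\big)+O_H\big(d\cdot\mathrm{poly}(1/\varepsilon,\log n)\big).$$
*The degrees of the polynomials are absolute constants.*

Theorem 2 implies Theorem 1 (see Section 6) and the conjecture of [BSS].

We keep the top-level plan of [KSS1]. If random walks are *trapped* in small sets, a local search finds the minor. If they *leak*, collisions between walks produce a dense minor. We replace the arguments for both cases.

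**The leaky case.** The proof in [KSS1] uses returning walks, a stratification of the vertices, a correlation lemma and an analysis of three types of path intersection. We use two observations instead.

1. Choose seeds by walks of length $s$ from a common vertex. For $t\gg s\log n$, walks of length $t$ from these seeds typically have similar endpoint distributions. This holds in every graph, so no mixing assumption is needed to get collisions.
2. Grow the branch set of each seed *first*, as a union of polylogarithmically many walks. It then contains every vertex that a walk from its seed is likely to visit. No small set outside it can block those walks, so the branch sets can be joined greedily.

**The trapped case.** The proof in [KSS1] uses projected Markov chains, Kac's formula, the Lovász–Simonovits curve and an iterative decomposition. We get the whole partition from one round of correlated sampling.

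### Tools and credit

We use elementary probability and the basic properties of entropy, including the data processing inequality and Pinsker's inequality $\|p-q\|_1^2\le 2D(p\|q)$ [CT]. The only other result used for Theorem 2 is exact minor testing. It is also used in [KSS1], and it affects only the running time.

**Fact** [RS1, KKR]. *For fixed $H$, one can decide in time $O_H(N^3)$ whether an $N$-vertex graph has an $H$-minor.*

By deleting and contracting as long as the answer stays "yes", one also finds the minor in polynomial time.

The three lemmas of Section 2 are standard, and we prove them in full. Lemma 3 is a form of the entropy method for random walks [KV, EK, BDKY]. Lemma 4 is correlated sampling [Br, KT, Ho]. Yoshida [Yo, §8.1] recently combined an entropy bound with shared random thresholds to obtain a partition in the setting of constraint satisfaction; that construction is close to the first step of our Section 4. Our definition of "trapped" is similar in spirit to the clipped norm of [KSS2]. Collisions of random walks entered property testing with the bipartiteness tester of Goldreich and Ron [GR], whose analysis was recently improved by Fei and Rubinfeld [FR]. Building minors from random walks in expanders goes back to Kleinberg and Rubinfeld [KR].

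## 2. Three standard lemmas

If $H$ has no edges, any $r$ vertices form an $H$-minor. So assume that $H$ has an edge, that $n\ge2$, and that $0<\varepsilon\le1$. Word operations and uniform random choices take unit time.

The *random walk* moves from $v$ to each neighbor with probability $1/(2d)$ and otherwise stays at $v$. A step costs at most one query. The transition matrix $P$ is symmetric, hence doubly stochastic, and $P(v,v)\ge 1/2$. An *$\ell$-walk* is a random walk of $\ell$ steps. We write $P^\ell_v=P^\ell(v,\cdot)$ for the distribution of its endpoint when it starts at $v$.

**Lemma 3 (nearby starting points are forgotten).** *Let $\ell,L\ge1$ be integers. Let $u$ be a uniformly random vertex, and let $a,b$ be the endpoints of two independent $\ell$-walks from $u$. Then*
$$\mathbb E\,\|P^L_a-P^L_b\|_1^2\le \frac{8\ell\ln n}{L}.$$

*Proof.* Let $X_0,X_1,\dots$ be the walk from a uniformly random vertex. It is stationary. Let $h_j=\mathrm{Ent}(X_j\mid X_0)$ be the conditional entropy in nats, so that $h_0=0$ and $h_j\le\ln n$. The Markov property and stationarity give $\mathrm{Ent}(X_{i+j}\mid X_0,X_i)=h_j$. Therefore
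$$h_{i+j}-h_j=I(X_i;X_{i+j}\mid X_0)=\mathbb E\,D\big(P^j_{X_i}\,\big\|\,P^{i+j}_{X_0}\big).\tag{1}$$

By data processing, the increments $h_{j+1}-h_j=I(X_1;X_{j+1}\mid X_0)$ are nonincreasing in $j$. The first $L$ increments sum to $h_L\le \ln n$, so each later one is at most $(\ln n)/L$. Pinsker's inequality and (1) now give
$$\mathbb E\,\|P^L_a-P^{\ell+L}_u\|_1^2\le 2(h_{\ell+L}-h_L)\le \frac{2\ell\ln n}{L}.$$
The same bound holds for $b$. Conclude by the triangle inequality and $(x+y)^2\le2x^2+2y^2$. ∎

**Lemma 4 (correlated sampling).** *Given probability distributions $(p_v)_{v\in V}$ on $V$, there is a random map $c:V\to V$ such that $c(v)$ has distribution $p_v$ and $\Pr[c(v)\ne c(w)]\le\|p_v-p_w\|_1$ for all $v,w$.*

*Proof.* Take one infinite sequence of independent uniform points of $V\times[0,1]$. Let $A_v=\{(x,y):y<p_v(x)\}$, a set of measure $1/n$. Let $c(v)$ be the first coordinate of the first point that falls in $A_v$. Then $c(v)$ has distribution $p_v$.

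If $c(v)\ne c(w)$, then the first point in $A_v\cup A_w$ lies in $A_v\triangle A_w$. The union has measure at least $1/n$, and the symmetric difference has measure $\|p_v-p_w\|_1/n$. ∎

**Lemma 5 (birthday paradox).** *Let $p,q$ be probability distributions on $V\cup\{\bot\}$ with $\sum_{x\in V}\min(p(x),q(x))\ge1/4$. Draw $k$ samples from each, all independently. With probability at least $1-12\sqrt n/k$, some vertex of $V$ occurs in both lists.*

*Proof.* Let $\mu(x)=\min(p(x),q(x))$ for $x\in V$. Independently replace each sample $x\in V$ from $p$ by $\bot$ with probability $1-\mu(x)/p(x)$, and do the analogous thing for $q$. This only destroys collisions, so we may assume $p=q=\mu$ on $V$.

Let $Z$ count the pairs of samples, one from each list, that equal the same vertex. Put $\sigma=k\|\mu\|_2$. Then $\mathbb EZ=\sigma^2$, and $\sigma\ge k/(4\sqrt n)$ by Cauchy–Schwarz. Pairs that share no sample are independent, so
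$$\operatorname{Var}Z\le k^2\|\mu\|_2^2+2k^3\|\mu\|_3^3\le\sigma^2+2\sigma^3 .$$
By Chebyshev's inequality, $\Pr[Z=0]\le\min(1,\sigma^{-2}+2\sigma^{-1})\le3/\sigma\le 12\sqrt n/k$. ∎

## 3. Parameters and the two cases

Define the following parameters, in this order.

| Parameter | Role |
|---|---|
| $\beta=\varepsilon/32$ | error probability |
| $s=\lceil128\,\varepsilon^{-2}\ln n\rceil$ | length of short walks |
| $m=\lceil8r/\varepsilon\rceil$ | number of seeds |
| $t=\lceil4m^2s\,(\ln n)/\beta\rceil$ | length of long walks |
| $\eta=1/(8r^2t)$ | threshold for hitting probabilities |
| $M=\lceil\eta^{-1}\ln(m(n+m)/\beta)\rceil$ | walks per branch set |
| $K=\lceil m^2M^2(t+1)^2/\beta\rceil$ | size of a trap |

The integers $s,m,t,M,K$ are all at most $\mathrm{poly}(r,1/\varepsilon,\log n)$. In particular, $t=O(r^2\varepsilon^{-5}\log^2n)$.

Call a pair $(u,a)$ *light* if $P^s(u,a)<1/K$. Let $\lambda$ be the probability that $(u,a)$ is light, where $u$ is a uniformly random vertex and $a$ is the endpoint of an $s$-walk from $u$.

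The *trapped case* is $\lambda\le\varepsilon/4$, and the *leaky case* is $\lambda>\varepsilon/4$. We give a procedure for each case. The algorithm runs both, so it does not need to know $\lambda$.

## 4. The trapped case

> **LocalSearch.** Let $Q=\lceil20rK/\varepsilon\rceil$.
>
> 1. If $n\le Q$, let $U=V$. Otherwise pick $Q$ independent uniform vertices, run $\lceil K\ln(10rK)\rceil$ independent $s$-walks from each, and let $U$ be the set of endpoints.
> 2. Query the induced subgraph $G[U]$ and search it for an $H$-minor with the exact algorithm.

**Proposition 6.** *If $\lambda\le\varepsilon/4$ and $G$ is $\varepsilon$-far from $H$-minor-free, then LocalSearch finds an $H$-minor with probability at least $4/5$.*

*Proof.* This is clear if $n\le Q$, so assume $n>Q$.

**A partition, used only in the analysis.** Apply Lemma 3 with $\ell=1$ and $L=s$. For an edge $vw$, the event $\{a,b\}=\{v,w\}$ occurs whenever $u\in\{v,w\}$, one walk stays at $u$, and the other crosses the edge. Its probability is therefore at least $\frac2n\cdot2\cdot\frac12\cdot\frac1{2d}=\frac1{dn}$. Hence
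$$\sum_{vw\in E}\|P^s_v-P^s_w\|_1\le dn\;\mathbb E\|P^s_a-P^s_b\|_1\le dn\sqrt{\frac{8\ln n}{s}}\le\frac{\varepsilon dn}4 .\tag{2}$$

Let $c$ be the random map given by Lemma 4 for $p_v=P^s_v$. For each $x\in V$, define the *part*
$$V_x=\{v:\ c(v)=x\ \text{ and }\ P^s(x,v)\ge1/K\}.$$
The parts are disjoint, and each has at most $K$ vertices. Since $P^s$ is symmetric, a vertex $v$ lies in no part exactly when $(v,c(v))$ is light. The expected number of such vertices is $\lambda n$.

If an edge $vw$ is not inside a part, then either $c(v)\neq c(w)$ or one of its ends lies in no part. By (2), the expected number of such edges is at most $\varepsilon dn/4+\lambda dn\le\varepsilon dn/2$. Fix a map $c$ for which there are at most $\varepsilon dn/2$ of them.

**Many parts contain minors.** Let $J$ be a connected component of $H$. We claim that $G[V_x]$ has a $J$-minor for more than $\varepsilon n/K$ vertices $x$.

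Suppose not. Delete all edges inside those parts, and all edges that are not inside any part. This deletes at most
$$\frac{\varepsilon n}K\cdot\frac{dK}2+\frac{\varepsilon dn}2=\varepsilon dn$$
edges. If $J$ has an edge, no $J$-minor remains, because $J$ is connected. If $J$ is a single vertex, no edge remains at all. In both cases no $H$-minor remains, which contradicts the assumption that $G$ is $\varepsilon$-far.

**The search finds them.** Treat the components of $H$ one at a time. For the current component $J$, read new uniform samples $x$ until $G[V_x]$ has a $J$-minor and $V_x$ was not chosen for an earlier component. Then choose $V_x$ for $J$.

Each sample succeeds with probability at least $\varepsilon/K-r/n\ge\varepsilon/(2K)$, since $n>Q$. The expected total number of samples needed is thus at most $2rK/\varepsilon\le Q/10$. By Markov's inequality, the $Q$ samples in step 1 suffice with probability at least $9/10$.

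The chosen parts have at most $rK$ vertices in total. A vertex of a chosen part $V_x$ is the endpoint of each walk from $x$ with probability at least $1/K$. It is therefore missing from $U$ with probability at most $1/(10rK)$.

So with probability at least $4/5$, every component receives a part and $U$ contains all these parts. The parts are disjoint, so $G[U]$ then has an $H$-minor. ∎

## 5. The leaky case

> **FindClique.** Let $k=\lceil12r^2\sqrt n\,\rceil$.
>
> 1. Pick a uniform vertex $u$. Let the *seeds* $a_1,\dots,a_m$ be the endpoints of $m$ independent $s$-walks from $u$.
> 2. For each $i$, let the *bush* $B_i$ be the set of all vertices visited by $M$ independent $t$-walks from $a_i$, including $a_i$ itself.
> 3. Call $B_i$ *isolated* if it is disjoint from every $B_j$ with $j\neq i$. If fewer than $r$ bushes are isolated, give up. Otherwise renumber so that $B_1,\dots,B_r$ are isolated, and set $F=\emptyset$.
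> 4. For each pair $1\le i<j\le r$ in turn:
>    - Run $k$ new $t$-walks from $a_i$ and $k$ from $a_j$. Discard every walk that visits $F$ or a bush $B_l$ with $l\in[r]\setminus\{i,j\}$.
>    - Take any two surviving walks, one from $a_i$ and one from $a_j$, with the same endpoint. If there are none, give up.
>    - In the union of these two walks, take a path from $B_i$ to $B_j$ with no interior vertex in $B_i\cup B_j$. Add its interior vertices to $F$.

Suppose the procedure does not give up. The bushes $B_1,\dots,B_r$ are disjoint and connected, and every two are joined by a path. The interiors of these paths avoid each other and all $r$ bushes. Adding each interior to the bush at one of its ends gives a $K_r$-minor. This is also an $H$-minor, and the procedure outputs it.

**Proposition 7.** *If $\lambda>\varepsilon/4$, then FindClique succeeds with probability at least $\beta/2$.*

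*Proof.* Call a seed $a_i$ light if $(u,a_i)$ is light. For a vertex $a$ and a fixed set $X\subseteq V$, let $\mathrm{hit}(a,X)$ be the probability that a $t$-walk from $a$ visits $X$. Consider the following events, which are determined by steps 1 and 2.

- **(A)** The seed $a_i$ is light for at least $r$ indices $i$.
- **(B)** Whenever $a_i$ is light, $B_i$ is isolated.
- **(C)** $\|P^t_{a_i}-P^t_{a_j}\|_1\le1$ for all $i,j$.
- **(D)** For every $i$, and every set $X$ that is either a single vertex or a bush $B_j$ with $j\ne i$: if $X\cap B_i=\emptyset$, then $\mathrm{hit}(a_i,X)\le\eta$.

**Event (A) has probability at least $4\beta$.** The number of indices with a light seed is at most $m$ and has mean $\lambda m$. So $\lambda m\le r+m\Pr[\mathrm A]$, which gives $\Pr[\mathrm A]\ge\varepsilon/4-\varepsilon/8=4\beta$.

**Event (B) fails with probability at most $\beta$.** Fix $i\ne j$, and condition on $u$ and $B_j$. Given $u$, the seed $a_i$ and its walks are independent of $B_j$. Fix one of these $M$ walks, a time $0\le\tau\le t$, and a vertex $x\in B_j$. The probability that $a_i$ is light and this walk is at $x$ at time $\tau$ equals
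$$\sum_{a:\ P^s(u,a)<1/K}P^s(u,a)\,P^\tau(a,x)\ \le\ \frac1K\sum_aP^\tau(a,x)=\frac1K .$$
Take a union bound over the walk, the time, the at most $M(t+1)$ vertices $x$, and the pair $(i,j)$. The total is at most $m^2M^2(t+1)^2/K\le\beta$.

**Event (C) fails with probability at most $\beta$.** By Lemma 3 with $\ell=s$ and $L=t$, and by Markov's inequality, the failure probability is at most $\binom m2\cdot8s(\ln n)/t\le\beta$.

**Event (D) fails with probability at most $\beta$.** Fix $i$, and condition on all seeds and on all bushes $B_j$ with $j\ne i$. This fixes the at most $n+m$ sets $X$ in question. A set with $\mathrm{hit}(a_i,X)>\eta$ is missed by all $M$ walks forming $B_i$ with probability at most $e^{-\eta M}$. A union bound over $X$ and $i$ gives $m(n+m)e^{-\eta M}\le\beta$.

Hence all four events hold with probability at least $\beta$. Fix such an outcome of steps 1 and 2. By (A) and (B), the procedure does not give up in step 3.

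**Step 4 succeeds with probability at least $1/2$.** Consider the turn of a pair $i<j$, and condition on everything before it. Each earlier path has fewer than $2t$ interior vertices, so $|F|\le r(r-1)t$. The new walks must therefore avoid at most $|F|+r\le r^2t$ obstacles: the single vertices of $F$ and the other $r-2$ bushes.

Each obstacle is disjoint from both $B_i$ and $B_j$. Event (D) covers all single vertices at once, so it applies however $F$ was chosen. Thus each new walk is discarded with probability at most $r^2t\,\eta=1/8$.

Record the endpoint of each new walk, or $\bot$ if the walk is discarded. Let $p$ and $q$ be the resulting distributions for walks from $a_i$ and $a_j$. On $V$, they are obtained from $P^t_{a_i}$ and $P^t_{a_j}$ by removing mass at most $1/8$ from each. By (C),
$$\sum_{x\in V}\min(p(x),q(x))\ \ge\ \Big(1-\tfrac12\|P^t_{a_i}-P^t_{a_j}\|_1\Big)-\frac18-\frac18\ \ge\ \frac14 .$$
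By Lemma 5, the procedure gives up at this pair with probability at most $12\sqrt n/k\le1/r^2$. There are fewer than $r^2/2$ pairs, so step 4 succeeds with probability at least $1/2$. ∎

## 6. Proofs of the theorems

**Proof of Theorem 2.** Run LocalSearch once, and run FindClique $\lceil4/\beta\rceil$ times independently. Output any $H$-minor found.

Suppose $G$ is $\varepsilon$-far from $H$-minor-free. If $\lambda\le\varepsilon/4$, the algorithm succeeds with probability at least $4/5$ by Proposition 6. Otherwise, by Proposition 7, it fails with probability at most $(1-\beta/2)^{4/\beta}\le e^{-2}<1/5$.

Over all repetitions, step 4 of FindClique uses
$$O(\beta^{-1}r^2kt)=O\big(r^6\varepsilon^{-6}\sqrt n\log^2n\big)$$
walk steps. Balanced search trees handle the membership tests and the matching of endpoints in $O(\log n)$ time per step. All other walks together have $\mathrm{poly}(r,1/\varepsilon,\log n)$ steps.

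Finally, $|U|\le\mathrm{poly}(r,1/\varepsilon,\log n)$. Reading $G[U]$ takes $d|U|$ queries, and the exact algorithm takes time $O_H(\mathrm{poly}(|U|))$. ∎

**Proof of Theorem 1.** The running time in Theorem 2 is $O_H\big(d\sqrt n\,(\varepsilon^{-1}\log n)^C\big)$ for an absolute constant $C$.

- If $\varepsilon\ge n^{-\delta}$, this is $O_{H,\delta}(d\,n^{1/2+2C\delta})$.
- If $\varepsilon<n^{-\delta}$, then $\sqrt n\log^Cn=O(n)$ and $n<\varepsilon^{-1/\delta}$, so it is $O_H(d\,\varepsilon^{-C-1/\delta})$. For all small $\delta$, we have $C+1/\delta\le2\exp(2/\delta)/\delta$. ∎

As in [KSS1], the result extends to all minor-closed properties.

**Corollary 8.** *Every minor-closed property has a one-sided tester that makes $O(\varepsilon^{-6}\sqrt n\log^2n)+d\cdot\mathrm{poly}(1/\varepsilon,\log n)$ queries. The implied constants depend only on the property.*

*Proof.* By the graph minor theorem [RS2], the property is defined by finitely many forbidden minors $H_1,\dots,H_b$. Suppose that for each $i$, some set of at most $\varepsilon dn/b$ edge deletions destroys all $H_i$-minors. Deleting the union of these sets gives a graph with the property. So a graph that is $\varepsilon$-far from the property is $(\varepsilon/b)$-far from $H_i$-minor-free for some $i$. Apply Theorem 2 to each $H_i$ with parameter $\varepsilon/b$, and reject if a minor is found. ∎
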